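\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\XX}{\mathbb X}
\newcommand{\YY}{\mathbb Y}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sU}{\mathsf U}
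\newcommand{\sL}{\mathsf L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bg}{\mathbf g}
\newcommand{\eps}{\epsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Landau-Lifshitz-Navier-Stokes Equations]{Landau-Lifshitz-Navier-Stokes Equations: Sharp Scaling for Large Deviations and Failure of the Energy Equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Landau-Lifshitz-Navier-Stokes equations with noise intensity $\eps$, truncated at frequency $m$. Gess, Heydecker and Wu proved large deviation bounds with the Quastel-Yau rate function when $\eps m^5\to0$, the lower bound being restricted to a class of paths. First, we show that these bounds hold, in a weaker topology, if and only if $\eps m\to0$. Secondly, we construct a Leray-Hopf solution of the Navier-Stokes equations, with force in $L^2_tH^{-1}_x$, which violates the energy equality. Thirdly, we deduce that the unrestricted lower bound is false, and we compute the true rate at the resulting counterexample.
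\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the small-noise large deviations of the Landau-Lifshitz-Navier-Stokes equations \cite{LL}
\begin{equation}\label{LLNS}
\partial_tu=\Delta u-(u\cdot\nabla)u-\nabla p-\sqrt\eps\,\nabla\cdot\xi,\qquad\nabla\cdot u=0
\end{equation}
on $\TT^3$, where the space-time white noise $\xi$ is regularised at a frequency $m\to\infty$. They are closely tied to the energy balance of the forced equations
\begin{equation}\label{forced}
\partial_tu=\Delta u-(u\cdot\nabla)u-\nabla p+f,\qquad\nabla\cdot u=0,\qquad f\in L^2_tH^{-1}_x.
\end{equation}
Gess, Heydecker and Wu \cite[Theorem 2.5]{GHW} proved an upper bound for \eqref{LLNS} with the rate function $\cI$ that Quastel and Yau \cite{QY} had found for a lattice gas. They proved the matching lower bound on the closure $\cC$ of a weak-strong uniqueness class. Their theorem thus carries two restrictions: the scaling relation $\eps m^5\to0$, and the class $\cC$. We show exactly how far the first can be relaxed for the truncated equation, and we show that the second cannot be removed.

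\medskip\noindent
The relation $\eps m^5\to0$ says that the It\^o correction in the energy balance vanishes. Our first main result, \textbf{Theorem \ref{thm:LDP}}, replaces it by $\eps m\to0$. In this range the kinetic energy $\eps m^3$ of the thermal fluctuations may diverge, so the energy inequality is of no use, and we rely instead on forward and backward martingales. The range is optimal: if $\eps m\not\to0$, the lower bound fails already at a smooth stationary shear flow. The theorem also improves the rate in the upper bound to a function $\cI^+\ge\cI$, and enlarges the set of paths on which the two bounds match.

\medskip\noindent
One would most like to have the full large deviation principle with rate $\cI$. It was observed in \cite[Remark 2.8]{GHW} that a solution of \eqref{forced} in the Leray class which violates the energy equality would rule this out. Such solutions were known for forces in $L^{2-\eta}_tH^{-1}_x$, $\eta>0$, by work of Cheskidov and Luo \cite{CL}, but not at the endpoint that matters for large deviations. Our second main result, \textbf{Theorem \ref{thm:anomaly}}, provides one. Its kinetic energy collapses to a point and disappears. The force alone cannot do this, since moving a unit of energy across one dyadic scale by forcing has a cost of order one. The nonlinearity must perform the transfer, with losses that are summable over the scales.

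\medskip\noindent
Reversing time gives paths along which any amount of energy appears from nothing at an arbitrarily small value of $\cI$. Our third main result, \textbf{Theorem \ref{thm:failure}}, concludes that the full principle with rate $\cI$ is false for every regularisation, scaling and initial law considered in \cite{GHW}.

\section{Statement of Results}

\subsection{Definitions}

\paragraph{\textbf{Function Spaces}}
Let $\TT^3=\R^3/\mathbb Z^3$, and let $H$ be the space of divergence-free fields in $L^2(\TT^3,\R^3)$, with norm $\|\cdot\|$ and Leray projection $\mathbf P$. Let $P_m$ be the orthogonal projection onto the subspace $H_m\subset H$ of fields with frequencies $|k|\le m$. We write $A=-\Delta$, $B(u)=\mathbf P\nabla\cdot(u\otimes u)$, and $\nabla^s$ for the symmetric gradient. We set
\[
\|f\|_{-1}=\sup\{\langle f,\varphi\rangle:\ \varphi\text{ smooth},\ \nabla\cdot\varphi=0,\ \|\nabla\varphi\|\le1\}.
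\]

\paragraph{\textbf{Path Spaces}}
Fix $T>0$. The path space of \cite{GHW} is
\[
\XX=L^2([0,T],H)\cap C([0,T],(H,\mathrm w))\cap L^2_{\mathrm w}([0,T],H^1),
\]
where $\mathrm w$ denotes the weak topology. We also use the space $\YY$ of divergence-free paths in $C([0,T],H^{-1}(\TT^3))$. Time reversal is $(\fT_tu)(s)=-u(t-s)$, and $\fT=\fT_T$.

\paragraph{\textbf{The Truncated Equation}}
For $u_0\in H$ and a standard Brownian motion $W$ in $H_m$, let $U$ solve
\begin{equation}\label{galerkin}
dU=-\big(AU+P_mB(U)\big)dt+\sqrt\eps\,A^{1/2}dW,\qquad U(0)\sim\mathcal G(P_mu_0,\eps P_m/2),
\end{equation}
with Gaussian initial datum independent of $W$. This is the Galerkin model of \cite{GHW} with unmollified noise. Throughout, $\eps\to0$ along an arbitrary sequence, and $m=m(\eps)\to\infty$.

\paragraph{\textbf{The Rate Functions}}
For $u\in\XX$ put $f_u=\partial_tu+Au+B(u)$. The rate function of \cite{QY,GHW} is
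\[
\cI(u)=\|u(0)-u_0\|^2+\cJ(u),\qquad\cJ(u)=\frac12\int_0^T\|f_u\|_{-1}^2\,dt.
\]
We write $\cJ_I$ for the same integral over an interval $I$. When $\cJ(u)<\infty$, define
\begin{gather*}
\cE_t(u)=\frac12\|u(t)\|^2-\frac12\|u(0)\|^2+\int_0^t\big(\|\nabla u\|^2-\langle f_u,u\rangle\big)ds,\\
\cI^+(u)=\cI(u)+2\sup_{0\le t\le T}\cE_t(u)\ \ge\ \cI(u).
\end{gather*}
The energy inequality reads $\cE_t\le0$ and the energy equality reads $\cE_t=0$. We set $\cI^+=\infty$ when $\cJ=\infty$, and $\cI=\cI^+=\infty$ on $\YY\setminus\XX$.

\begin{definition}
Let $\cC_0$ be the set of $u\in\XX$ with $\cJ(u)<\infty$ such that every $v\in\XX$ with $v(0)=u(0)$, $f_v=f_u$ and $\sup_t\cE_t(v)\le0$ equals $u$. Let $\cC$ be the set of $u\in\XX$ for which there are $u^n\in\cC_0$ with $u^n\to u$ in $\XX$ and $\cI(u^n)\to\cI(u)<\infty$.
\end{definition}

Thus $\cC$ is the largest class allowed in \cite[Theorem 2.5]{GHW}, apart from paths of infinite rate. It does not depend on $u_0$. By \cite[Lemmas 6.6, 6.7]{GHW}, it contains every path of finite rate in $L^4([0,T]\times\TT^3)$.

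\subsection{Main Results}

\begin{theorem}[Large deviations in the optimal range]\label{thm:LDP}
Let $U$ solve \eqref{galerkin}.
\begin{enumerate}[label=\roman*)]
\item Suppose that $\eps m\to0$. Then, for every closed $\mathcal V\subset\YY$ and every open $\cU\subset\YY$,
\begin{align}
\limsup_{\eps\to0}\eps\log\PP(U\in\mathcal V)&\le-\inf_{\mathcal V}\cI^+,\label{UB}\\
\liminf_{\eps\to0}\eps\log\PP(U\in\cU)&\ge-\inf_{\cU\cap(\cC\cup\fT\cC)}\cI^+,\label{LB}
\end{align}
and $\cI^+=\cI$ on $\cC$. If $\eps m^5\to0$, both bounds also hold in the topology of $\XX$.
\item Suppose that $\limsup\eps m>0$. Then there are a smooth, time-independent path $u$ and an open set $\cU\ni u$ in $\YY$ with $\liminf\eps\log\PP(U\in\cU)<-\cI(u)$.
\end{enumerate}
\end{theorem}

Some weakening of the topology is unavoidable in i), since $\E\|U\|^2\gtrsim\eps m^3$ and $\E\|\nabla U\|^2\gtrsim\eps m^5$ in equilibrium. Our next result is deterministic.

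\begin{theorem}[Anomalous dissipation]\label{thm:anomaly}
For every $E>0$ there is $u\in\XX$ with $u(0)=0$ and $\cJ(u)<\infty$ such that:
\begin{enumerate}[label=\roman*)]
\item $u$ is bounded on $[0,t]\times\TT^3$ for each $t<T$, and $u(T)=0$;
\item as $t\uparrow T$, the support of $u(t)$ shrinks to a point and $\|u(t)\|^2\to E$;
\item $\cE_t(u)=0$ for $t<T$, while $\cE_T(u)=-E/2$;
\item $u\in\cC_0$.
\end{enumerate}
\end{theorem}

So $u$ is the unique Leray-Hopf solution of \eqref{forced} from rest with force $f_u\in L^2_tH^{-1}_x$, and its energy inequality is strict. In particular, weak-strong uniqueness does not imply the energy equality for \eqref{forced}. This question goes back to \cite{BC}. A positive answer is given in \cite[Theorem 2.7]{GHW} for classes invariant under time reversal, and we see that this hypothesis cannot be dropped.

\begin{theorem}[Failure of the unrestricted lower bound]\label{thm:failure}\
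\begin{enumerate}[label=\roman*)]
\item Let $\mu^\eps$ be any of the families of laws on $\XX$ in \cite[Theorem 2.5]{GHW}, with its rate function $\cI=\cI_0(u(0))+\cJ(u)$. The open sets $\cU_R=\{u\in\XX:\sup_t\|u(t)\|^2>R\}$ satisfy
\[
\inf_{\cU_R}\cI=0\quad\text{for every }R,\qquad\text{but}\qquad\lim_{R\to\infty}\limsup_{\eps\to0}\eps\log\mu^\eps(\cU_R)=-\infty.
\]
\item Let $U$ solve \eqref{galerkin} with $\eps m\to0$, and let $v=\fT u$ with $u$ as in Theorem \ref{thm:anomaly}. Then $\cI(v)<\infty$ and, with infima over neighbourhoods in $\YY$,
\[
\inf_{\cU\ni v}\liminf_{\eps\to0}\eps\log\PP(U\in\cU)=\inf_{\cU\ni v}\limsup_{\eps\to0}\eps\log\PP(U\in\cU)=-\big(\cI(v)+E\big).
\]
\end{enumerate}
\end{theorem}

Part ii) shows that $\cI^+\ne\cI$ and that $\cC\cup\fT\cC$ is strictly larger than $\cC$.

\begin{remark}
Three things are not proved here. Theorem \ref{thm:LDP} does not treat the untruncated equation with mollified noise, although Theorem \ref{thm:failure} i) does. We do not identify the true rate outside $\cC\cup\fT\cC$; a path that first loses and later regains energy should pay for the gain, which $\cI^+$ need not detect. Finally, the force in Theorem \ref{thm:anomaly} is rough, and nothing is claimed about the unforced equations.
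\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:prelim} reduces the problem to equilibrium and gives the basic exponential inequality, from which the estimates of Section \ref{sec:exp} follow. Theorem \ref{thm:LDP} is proved in Sections \ref{sec:UB}--\ref{sec:sharp}. Section \ref{sec:construction}, which is independent of these, proves Theorem \ref{thm:anomaly}. Theorem \ref{thm:failure} is deduced in Section \ref{sec:failure}.

\subsection{Comments on the literature}

\paragraph{\textbf{The Critical Scaling}}
The scaling $\eps m\asymp1$ is that of the lattice gas in \cite{QY}. For Gaussian fluctuations it is known to be the scaling at which the nonlinearity renormalises the viscosity. See Cannizzaro, Gubinelli and Toninelli \cite{CGT} for the Burgers equation, and Jin and Perkowski \cite{JP} and Kotitsas, Romito, Yang and Zhu \cite{KRYZ} for \eqref{LLNS}. Those works do not address large deviations. Our tools are the forward-backward decomposition of Lyons and Zheng \cite{LZ}, used for singular SPDEs in \cite{GJ}, and superexponential replacement in the spirit of \cite{KOV}. The quadratic corrector in Section \ref{sec:sharp} is modelled on the resolvent bounds of \cite{LQSY}. The use of weak-strong uniqueness, and the link between time reversal and the energy balance, are taken from \cite{GHW}.

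\paragraph{\textbf{Failure of Predicted Rate Functions}}
Heydecker showed that the predicted rate function fails for Kac's process \cite{H23}, and found pathological large deviations for the KMP process \cite{H26}. The extra term in $\cI^+$ resembles the Jensen-Varadhan functional for conservation laws; see \cite{Mar}.

\paragraph{\textbf{Singular Solutions and the Energy Equality}}
The closest predecessor of Theorem \ref{thm:anomaly} is \cite{CL}. The dissipation anomalies of \cite{BDL,CP} concern the limit of vanishing viscosity. The forced singular solutions of Galdi and Gazzola \cite{GG} satisfy the energy equality. OpenAI \cite{OAI} constructed blowup with a smooth force; see also Lei and Ren \cite{LR}. There the energy of the collapsing core tends to zero, as discussed in \cite{PG}.

Our construction shares its outline with \cite{OAI,LR}: a slender axisymmetric flow, radial moment conditions, and wave pulses whose mean stress cancels the residual. In those works the stress lies in a cone in which the pulses extract energy from the shear. Here the pulses must do almost no net work, so the stress has to be \emph{orthogonal} to the shear. We arrange this by a preliminary oscillation in time, and then use shearing waves of the type studied by Orr \cite{Orr} and by Craik and Criminale \cite{CC}. Cancelling a stress by oscillations is the basic idea of convex integration \cite{DLS}, and temporal correctors appear in \cite{CL22}.

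\section{Preliminary}\label{sec:prelim}

For $u\in\YY$ define the local rates
\[
\underline I(u)=-\inf_{\cU\ni u}\limsup_{\eps\to0}\eps\log\PP(U\in\cU),\qquad
\overline I(u)=-\inf_{\cU\ni u}\liminf_{\eps\to0}\eps\log\PP(U\in\cU).
\]
Both are lower semicontinuous, and $\underline I\le\overline I$.

\begin{lemma}\label{lem:tilt}
Changing the initial mean from $0$ to $u_0$ preserves exponential tightness and the property $\underline I(u)=\infty$. If $u(0)\in H$, it adds $\|u_0\|^2-2\langle u(0),u_0\rangle$ to $\underline I(u)$ and to $\overline I(u)$.
\end{lemma}

\begin{proof}
The density between the two laws is $\exp\{\eps^{-1}(2\langle U(0),u_0\rangle-\|P_mu_0\|^2)\}$. Its second moment is at most $e^{C/\eps}$, so the first claim follows from Cauchy-Schwarz. Under either law, $\langle U(0),u_0-P_Ku_0\rangle$ is Gaussian, with mean and $\eps^{-1}$ times variance bounded by $\|u_0-P_Ku_0\|^2$. Its modulus therefore exceeds a given $\theta>0$ with probability at most $2e^{-C_K/\eps}$, where $C_K\to\infty$ as $K\to\infty$. Since $v\mapsto\langle v(0),P_Ku_0\rangle$ is continuous on $\YY$, the second claim follows on letting $K\to\infty$ and $\theta\to0$.
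\end{proof}

The same quantity is added to $\cI$ and $\cI^+$. We therefore \emph{assume $u_0=0$ until the end of Section \ref{sec:sharp}}. The vector field $P_mB$ on $H_m$ is divergence-free and tangent to spheres. Hence $U$ is stationary, and $\fT_tU$ has the same law as $U$ on $[0,t]$; see \cite[Lemma 3.3]{GHW}.

From $f_{\fT_tu}(s)=(f_u-2Au)(t-s)$ we obtain, when $\cJ(u)<\infty$,
\begin{equation}\label{reversal}
\|u(t)\|^2+\cJ_{[0,t]}(\fT_tu)+\cJ_{[t,T]}(u)=\cI(u)+2\cE_t(u),\qquad\cE_t(\fT u)=\cE_{T-t}(u)-\cE_T(u).
\end{equation}
In particular $\cI^+(\fT u)=\cI^+(u)$.

For a vector field $Z$ on $H_m$, let $\dv Z$ be its divergence in the variable $U\in H_m$, and put $\delta Z=\langle U,Z\rangle-\frac\eps2\dv Z$.

\begin{lemma}\label{lem:FB}
Let $Z:H_m\to H_m$ and $G:H_m\to\R$ be polynomials such that the values of $Z$ and of the gradient $G'$ have zero spatial mean. Then $\E e^{\Xi/\eps}\le1$ for every $t\le T$, where
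\[
\Xi=G(U(t))-G(U(0))+\int_0^t\Big(\delta Z+\langle G',B(U)\rangle-\frac12\|Z\|_{-1}^2-\frac12\|A^{1/2}G'\|^2\Big)ds.
\]
\end{lemma}

\begin{proof}
Put $M^Z=\sqrt\eps\int_0^t\langle A^{-1/2}Z(U),dW\rangle$. The process $U(t-\cdot)$ solves \eqref{galerkin} with $-B$ in place of $B$; let $\hat M^Z$ be the corresponding integral for it. A Stratonovich integral changes sign under time reversal. So
\begin{align*}
\int_0^t\langle A^{-1}Z,\circ\,dU\rangle&=M^Z-\int_0^t\big(\delta Z+\langle A^{-1}Z,B(U)\rangle\big)ds\\
&=-\hat M^Z+\int_0^t\big(\delta Z-\langle A^{-1}Z,B(U)\rangle\big)ds.
\end{align*}
Thus $M^Z+\hat M^Z=2\int_0^t\delta Z\,ds$. For $Y=AG'$ the left side is $G(U(t))-G(U(0))$, which gives
\[
M^Y-\hat M^Y=2G(U(t))-2G(U(0))+2\int_0^t\langle G',B(U)\rangle\,ds.
\]
Consequently $\Xi$ is the average of
\[
M^{Z+Y}-\frac12\int_0^t\|Z+Y\|_{-1}^2ds\qquad\text{and}\qquad\hat M^{Z-Y}-\frac12\int_0^t\|Z-Y\|_{-1}^2ds.
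\]
For each of these, the exponential of $\eps^{-1}$ times it has mean at most one. We conclude by Cauchy-Schwarz.
\end{proof}

\section{Exponential estimates}\label{sec:exp}

In Sections \ref{sec:exp}--\ref{sec:LB} we assume $\eps m\to0$. We write $\sL(\,\cdot\,)=\limsup_{\eps\to0}\eps\log\PP(\,\cdot\,)$. For a divergence-free trigonometric polynomial $\varphi$, let
\[
R_K(\varphi)=\langle U\otimes U-P_KU\otimes P_KU,\nabla\varphi\rangle.
\]

\begin{lemma}\label{lem:exp}
Fix $K\ge1$ and $R,\theta>0$. Then
\begin{gather}
\sL\Big(\sup_t\|P_KU\|^2>R\Big)\le-R,\qquad\sL\Big(\int_0^T\|\nabla P_KU\|^2dt>R\Big)\le-\frac R2,\label{energy}\\
\sL\Big(\sup_t\|U-P_KU\|_{H^{-1}}>\theta\Big)\le-K^2\theta^2.\label{tail}
\end{gather}
If $\varphi$ has frequencies at most $K/2$, then for some $c_\varphi>0$ independent of $K$,
\begin{equation}\label{replace}
\sL\Big(\sup_t\Big|\int_0^tR_K(\varphi)\,ds\Big|>\theta\Big)\le-c_\varphi K^2\theta.
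\end{equation}
\end{lemma}

\begin{proof}
We first remove the suprema. Divide $[0,T]$ into $\lceil\eps^{-20}\rceil$ equal steps $[t_j,t_{j+1}]$. Outside an event with $\sL=-\infty$, we have $\|U(t_j)\|\le\eps^{-2}$ and $\|U(t)-U(t_j)\|\le\eps$ on every step. Indeed, $m\le\eps^{-1}$ and $\dim H_m\le C\eps^{-3}$, so the first bound is a Gaussian tail estimate. For the second, the drift is at most $C\eps^{-7}$ while $\|U\|\le2\eps^{-2}$. Each coordinate of the noise has variance at most $C\eps^{19}$ over a step, so it moves by more than $\eps^3$ with probability at most $Ce^{-c\eps^{-13}}$. By a union bound, it now suffices to prove the estimates at a fixed time, uniformly in that time.

The first bound in \eqref{energy} is then a Gaussian tail estimate in fixed dimension. For \eqref{tail}, the Gaussian vector $U-P_KU$ in $H^{-1}$ has mean square at most $C\eps m\to0$ and variance at most $\eps/(2K^2)$ in each direction, so Gaussian concentration applies. Lemma \ref{lem:FB} with $G=0$ and $Z=AP_KU$ gives
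\[
\E\exp\Big\{\frac1{2\eps}\int_0^T\|\nabla P_KU\|^2dt\Big\}\le e^{CK^5T},
\]
and hence the second bound in \eqref{energy}.

For \eqref{replace}, let $M$ be multiplication by $\nabla^s\varphi$, and set
\[
Z_1=(P_m-P_K)M(U+P_KU),\qquad Z_2=A^{-1}(P_m-P_{K/2})U,\qquad Y=\|(P_m-P_{K/2})U\|_{-1}^2.
\]
Then $\langle U,Z_1\rangle=R_K(\varphi)$. Also $\dv Z_1=\tr((P_m-P_K)M)=0$, because $\nabla^s\varphi$ has mean zero. The coefficient of $Z_1$ at frequency $k$ involves only frequencies $l$ of $U$ with $K/2<|l|\le\frac32|k|$. Hence $\|Z_1\|_{-1}^2\le C_\varphi Y$. Next,
\[
\langle U,Z_2\rangle=Y,\qquad\dv Z_2\le C\sum_{0<|k|\le m}|k|^{-2}\le Cm,\qquad\|Z_2\|_{-1}^2\le K^{-4}Y.
\]
Take $Z=\pm\lambda Z_1+\frac12K^4Z_2$ with $\lambda=K^2/(2\sqrt{C_\varphi})$. The terms in $Y$ cancel, and
\[
\delta Z-\tfrac12\|Z\|_{-1}^2\ge\pm\lambda R_K(\varphi)-CK^4\eps m.
\]
Since $\eps m\to0$, Lemma \ref{lem:FB} and Chebyshev's inequality give \eqref{replace}.
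\end{proof}

\begin{proposition}\label{prop:tight}
The laws of $U$ are exponentially tight in $\YY$.
\end{proposition}

\begin{proof}
By \eqref{energy}, \eqref{tail} and the Arzel\`a-Ascoli theorem, we need only control the modulus of continuity of $\langle U,\varphi\rangle$ for each Fourier mode $\varphi$. For $m$ large,
\begin{equation}\label{mode}
d\langle U,\varphi\rangle=\big(-\langle U,A\varphi\rangle+\langle P_KU\otimes P_KU,\nabla\varphi\rangle+R_K(\varphi)\big)dt+\sqrt\eps\,\langle A^{1/2}\varphi,dW\rangle.
\end{equation}
Fix $\theta,\Lambda>0$. Choose $K$ so that the right side of \eqref{replace} is below $-\Lambda$. By \eqref{energy}, the first two drift terms are bounded by a constant outside an event with $\sL\le-\Lambda$. The last term is $\sqrt\eps$ times a Brownian motion. So for small $\tau$, outside an event with $\sL\le-\Lambda$, all increments over times at most $\tau$ are at most $3\theta$.
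\end{proof}

\section{Upper bound of the Large Deviation Principle}\label{sec:UB}

\begin{proposition}\label{prop:UB}
We have $\underline I\ge\cI^+$ on $\YY$. Consequently \eqref{UB} holds.
\end{proposition}

\begin{proof}
If $u\notin\XX$, then $\sup_t\|P_Ku\|^2$ or $\int\|\nabla P_Ku\|^2$ tends to infinity with $K$. Both are continuous on $\YY$, so $\underline I(u)=\infty$ by \eqref{energy}.

Let $u\in\XX$. Consider divergence-free test functions $\varphi$ which are trigonometric polynomials in $x$ with coefficients smooth in time. For $I=[t_1,t_2]$ put
\[
\Lambda_I(\varphi,v)=\langle v,\varphi\rangle\Big|_{t_1}^{t_2}-\int_I\Big(\langle v,\partial_t\varphi-A\varphi\rangle+\langle v\otimes v,\nabla\varphi\rangle+\frac12\|\nabla\varphi\|^2\Big)dt.
\]
Then $\sup_\varphi\Lambda_I(\varphi,u)=\cJ_I(u)$. For large $m$, the variable $e^{\Lambda_I(\varphi,U)/\eps}$ has conditional mean one given $U(t_1)$. Fix $t$, test functions $\varphi_1,\varphi_2$ and a trigonometric polynomial $\psi\in H$, and let
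\[
\Gamma(v)=2\langle\psi,v(t)\rangle-\|\psi\|^2+\Lambda_{[0,t]}(\varphi_1,\fT_tv)+\Lambda_{[t,T]}(\varphi_2,v).
\]
Given $U(t)$, the past and the future are independent, and $\fT_tU$ is again a stationary solution. Therefore $\E e^{\Gamma(U)/\eps}=1$.

Define $\Gamma_K$ by replacing $v\otimes v$ with $P_Kv\otimes P_Kv$ in $\Gamma$. It is continuous on $\YY$, and $\Gamma_K(u)\to\Gamma(u)$. By \eqref{replace} and an integration by parts in time, $\sL(|\Gamma-\Gamma_K|(U)>\theta)\to-\infty$ as $K\to\infty$. Apply Chebyshev's inequality on the neighbourhood $\{\Gamma_K>\Gamma(u)-\theta\}$ of $u$, for large $K$. This gives $\underline I(u)\ge\Gamma(u)-2\theta$. Optimising,
\[
\underline I(u)\ge\|u(t)\|^2+\cJ_{[0,t]}(\fT_tu)+\cJ_{[t,T]}(u)\qquad\text{for every }t.
\]
If $\cJ(u)=\infty$, take $t=0$; otherwise use \eqref{reversal}. The bound \eqref{UB} follows for compact sets by a finite covering, and for closed sets by Proposition \ref{prop:tight}.
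\end{proof}

\section{Lower bound of the Large Deviation Principle}\label{sec:LB}

The tilted process has no useful pathwise energy inequality. We recover the energy inequality for its limit points from the improved upper bound.

\begin{proposition}\label{prop:LB}
We have $\overline I\le\cI$ on $\cC$.
\end{proposition}

\begin{proof}
Convergent sequences in $\XX$ converge in $\YY$, and $\overline I$ is lower semicontinuous. So we may assume $u\in\cC_0$. Let $\PP^\eps$ be the law of $U$. Let $\QQ^\eps$ be the law of the solution of \eqref{galerkin} with initial mean $P_mu(0)$ and additional drift $P_mf_u$. By Girsanov's theorem, under $\QQ^\eps$,
\[
\eps\log\frac{d\QQ^\eps}{d\PP^\eps}=\|P_mu(0)\|^2+\frac12\int_0^T\|P_mf_u\|_{-1}^2dt+\text{a centred Gaussian of variance }O(\eps).
\]
This tends to $\cI(u)$ in probability. Hence, along any subsequence and for any events $F_\eps$,
\begin{equation}\label{transfer}
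\liminf\QQ^\eps(F_\eps)>0\quad\Longrightarrow\quad\liminf\eps\log\PP^\eps(F_\eps)\ge-\cI(u).
\end{equation}
By \eqref{transfer} and Proposition \ref{prop:tight}, the family $\QQ^\eps$ is tight. Let $v$ belong to the support of a limit point. Applying \eqref{transfer} to neighbourhoods of $v$ gives $\underline I(v)\le\cI(u)$. By Proposition \ref{prop:UB}, $\cI^+(v)\le\cI(u)$, and in particular $v\in\XX$.

We next identify $v$. Under $\QQ^\eps$ we have $U(0)\to u(0)$ in $H^{-1}$ in probability, so $v(0)=u(0)$. Fix a Fourier mode $\varphi$ and $\theta>0$. For $K$ large, the event in \eqref{replace} has vanishing $\QQ^\eps$-probability, by \eqref{transfer}. Passing to the limit in \eqref{mode}, with the additional drift, gives
\[
\sup_t\Big|\langle v(t)-v(0),\varphi\rangle+\int_0^t\big(\langle v,A\varphi\rangle-\langle P_Kv\otimes P_Kv,\nabla\varphi\rangle-\langle f_u,\varphi\rangle\big)ds\Big|\le\theta.
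\]
Letting $K\to\infty$ and then $\theta\to0$ shows that $f_v=f_u$.

It follows that $\cI(v)=\cI(u)\ge\cI^+(v)$, that is, $\sup_t\cE_t(v)\le0$. Since $u\in\cC_0$, we conclude that $v=u$. Thus $\QQ^\eps\to\delta_u$, and \eqref{transfer} gives $\overline I(u)\le\cI(u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LDP} i)]
On $\cC$ we have $\cI\le\cI^+\le\underline I\le\overline I\le\cI$. Both $\overline I$ and $\cI^+$ are invariant under $\fT$, so $\overline I=\cI^+$ on $\cC\cup\fT\cC$. This is \eqref{LB}. If $\eps m^5\to0$, the laws are exponentially tight in $\XX$ by \cite[Corollary 4.2]{GHW}. The topologies of $\XX$ and $\YY$ agree on compact subsets of $\XX$, so both bounds transfer to $\XX$.
\end{proof}

\section{Sharpness of the scaling relation}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:LDP} ii)]
Pass to a subsequence along which $\eps m\ge m_*>0$. Let $e_1,e_2,e_3$ be the standard basis. For an integer $\kappa$ to be chosen, set
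\[
u=\sqrt2\sin(2\pi\kappa x_2)\,e_1,\qquad\lambda=4\pi^2\kappa^2.
\]
As a constant path, $u$ has $\cI(u)=1+\lambda T/2$. Below, $C$ and $c_0$ are absolute constants, and $m$ is large depending on $\kappa$.

\textbf{Step 1. A quadratic corrector.}
Let $\Pi=P_m-P_{m/2}$ and $\cM=\Pi(\nabla^su)\Pi$. This is a symmetric operator of norm at most $\sqrt\lambda$. For $\theta\in(0,1)$ put $c=\theta/(\eps m^3)$. We apply Lemma \ref{lem:FB} with
\[
G=\frac c2\langle U,\cM U\rangle,\qquad Z=\lambda u-c\,\cM B(U).
\]
The cubic terms cancel in $\delta Z+\langle G',B(U)\rangle$. The derivative of $B$ at $U$ is $w\mapsto\mathbf P(U\cdot\nabla w+w\cdot\nabla U)$, and only its symmetric part contributes to a trace against $\cM$. Therefore
\[
\delta Z+\langle G',B(U)\rangle=\lambda\langle U,u\rangle+\frac\theta{2m^3}\beta(U),\qquad\beta(U)=\tr\big(\cM\,\Pi(\nabla^sU)\Pi\big).
\]
The linear form $\beta$ depends only on the modes $\pm\kappa e_2$ of $U$. Hence $|\beta(U)-\beta(u)|\le C\lambda m^3\|P_\kappa U-u\|$.

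Moreover $\beta(u)=\|\cM\|_{\rm HS}^2$. Let $\pi_\xi$ be the projection of $\R^3$ onto $\xi^\perp$. As $m\to\infty$, the Riemann sum $\beta(u)/(\lambda m^3)$ converges to a positive absolute constant times
\[
\int_{1/2<|\xi|<1}\big|\pi_\xi(e_1\otimes e_2+e_2\otimes e_1)\pi_\xi\big|^2d\xi>0.
\]
So $\beta(u)\ge2c_0\lambda m^3$. On the open set $\cU=\{v:\sup_t\|P_\kappa v(t)-u\|<\rho\}$ we obtain
\begin{equation}\label{gain}
\delta Z+\langle G',B(U)\rangle\ge\lambda(1+c_0\theta-C\rho).
\end{equation}

\textbf{Step 2. The error terms.}
Since $u$ is orthogonal to the range of $\Pi$,
\[
\|Z\|_{-1}^2\le\lambda+Cc^2\lambda\|U\|_{L^4}^4,\qquad\|A^{1/2}G'\|^2\le Cc^2\lambda m^2\|U\|^2,\qquad|G|\le c\sqrt\lambda\,\|U\|^2.
\]
The $L^4$ norm is $Cm^{3/4}$-Lipschitz on $H_m$ by Bernstein's inequality, and $\E\|U\|_{L^4}^2\le C\eps m^3$. With $p=m^{3/2}$, Gaussian concentration gives $(\E\|U(t)\|_{L^4}^{4p})^{1/p}\le C(\eps m^3)^2$. By the inequalities of Minkowski and Markov, outside an event of probability $3e^{-p}$,
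\[
\|U(0)\|^2+\|U(T)\|^2\le C\eps m^3,\qquad\int_0^T\|U\|_{L^4}^4dt\le CT(\eps m^3)^2.
\]
This event is superexponentially small, since $\eps p\to\infty$. Outside it, and on $\{U\in\cU\}$, we find from \eqref{gain} that
\[
\Xi\ge\lambda T\Big(\frac12+c_0\theta-C\rho-C\theta^2(1+m_*^{-1})\Big)-C\sqrt\lambda.
\]
Choose $\theta$ and then $\rho$ small, depending only on $m_*$, so that the bracket exceeds $\frac12$. Then choose $\kappa$ so large that the right side exceeds $1+\lambda T/2$. Lemma \ref{lem:FB} now gives $\overline I(u)>\cI(u)$.
\end{proof}

\section{Construction of anomalous dissipation}\label{sec:construction}

The notation of this section is independent of Sections \ref{sec:prelim}--\ref{sec:sharp}. We work on $\R^3$ with compactly supported fields. We put $\cN(u)=\partial_tu+\nabla\cdot(u\otimes u)$, and we write $\|\cdot\|_*$ for the analogue of $\|\cdot\|_{-1}$ with compactly supported test fields. The aim is a collapsing field with $\int(\|\nabla u\|^2+\|\cN(u)\|_*^2)\,dt<\infty$.

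\subsection{Slender flows}
We use cylindrical coordinates $(r,\theta,z)$, a large aspect ratio $K$, and the slow variables $\zeta=z/K$ and $s=t/K$. A pair $J=(J_\theta,J_z)$ is identified with $J_\theta e_\theta+J_ze_z$, and $J^\perp=(-J_z,J_\theta)$. For a pair $\sU=(V,W)$ depending on $(r,\zeta,s)$, define
\begin{gather*}
D\sU=\big(r\partial_r(V/r),\ \partial_rW\big),\qquad D^*J=-\big(r^{-2}\partial_r(r^2J_\theta),\ r^{-1}\partial_r(rJ_z)\big),\\
\Sigma[\sU]=|\partial_r\sU|^2-V^2/r^2,\qquad P=-\int_r^\infty V^2\,\frac{dr'}{r'},\qquad v=-\frac1r\int_0^r\partial_\zeta W\,r'dr'.
\end{gather*}
Here $D\sU$ is the shear, and $D^*$ is the adjoint of $D$ in $L^2(r\,dr)$. If $\sU$ has compact support and $\int Wr\,dr=0$, then $u[\sU]=K^{-1}ve_r+\sU$ is compactly supported and divergence-free. A direct computation gives
\begin{gather}
\cN(u[\sU])+\nabla P=K^{-1}F[\sU]+K^{-2}(\partial_sv+v\partial_rv+W\partial_\zeta v)e_r,\label{residual}\\
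F[\sU]=(\partial_s+v\partial_r+W\partial_\zeta)\sU+(vV/r,\ \partial_\zeta P).\notag
\end{gather}
Using $\partial_r(rv)+r\partial_\zeta W=0$ and $\int Pr\,dr=-\frac12\int V^2r\,dr$, we find
\begin{equation}\label{laws}
\begin{aligned}
\int F_\theta\,r^2dr&=\partial_s\int Vr^2dr+\partial_\zeta\int VWr^2dr,\\
\int F_z\,r\,dr&=\partial_s\int Wr\,dr+\partial_\zeta\int\big(W^2-\tfrac12V^2\big)r\,dr,\\
\int F\cdot\sU\,r\,dr&=\partial_s\int\tfrac12|\sU|^2r\,dr+\partial_\zeta\int\big(\tfrac12|\sU|^2+P\big)Wr\,dr.
\end{aligned}
\end{equation}

All fields below are supported in the tube $\{r\le1,\ 0\le z\le2K\}$, and $t\in[-K,-K/2]$. We use the normalised norms
\[
|G|_2^2=K^{-2}\iint|G|^2dx\,dt,\qquad\nn F^2=K^{-2}\int\|F\|_*^2dt.
\]
Gradients have $\nn\cdot$ equal to zero. For $J$ with components independent of $\theta$, and any $G$ and $F$,
\begin{equation}\label{norms}
\nn{\nabla\cdot G}\le|G|_2,\qquad\nn{D^*J}\le2|J|_2,\qquad\nn F\le C\sqrt{\log K}\,|F|_2.
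\end{equation}
The second bound holds because $-D^*J$ is the divergence, in the second index, of $J_\theta(e_r\otimes e_\theta+e_\theta\otimes e_r)+J_ze_z\otimes e_r$. The third is Schur's test for the kernel $|x-x'|^{-1}$, whose integral over the tube is $O(\log K)$.

\subsection{The background flow}

\begin{lemma}\label{lem:profile}
Let $g(r)=r^2(1-r)_+^3$. There is a pair $\sU_*=(V_*,W_*)\in C^2[0,\infty)$, smooth on $[0,1]$, zero for $r\ge1$ and $O(r^2)$ at $r=0$, such that $\Sigma[\sU_*]\ge cg^2$ for some $c>0$ and
\begin{gather}
\int W_*r\,dr=\int V_*r^2dr=\int V_*W_*r^2dr=\int\big(W_*^2-\tfrac12V_*^2\big)r\,dr=0,\label{moments}\\
\int\big(\tfrac12|\sU_*|^2+P_*\big)W_*r\,dr=-\int\tfrac12|\sU_*|^2r\,dr.\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
Choose $W_0\in C_c^\infty(\frac35,\frac45)$ with $\int W_0r\,dr=0$ and $\int W_0^3r\,dr\ne0$. Choose $V_0\in C_c^\infty(\frac15,\frac25)$ with $\int V_0r^2dr=0$ and $\int V_0^2r\,dr=2\int W_0^2r\,dr$. Then $\sU_0=(V_0,W_0)$ satisfies \eqref{moments}, and the left side of \eqref{flux} is $\frac12\int W_0^3r\,dr\neq0$.

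The gradients of the four moments in $L^2(r\,dr)$ are $(0,1)$, $(r,0)$, $(rW_0,rV_0)$ and $(-V_0,2W_0)$. They are linearly independent on $(\frac15,\frac45)$, as one sees by looking first between the two supports and then on the support of $V_0$. By the implicit function theorem, for large $k$ there is $\sU_k'$ in a fixed four-dimensional subspace of $C_c^\infty(\frac15,\frac45)^2$, tending to zero, such that
\[
\sU_k=\sU_0+\sU_k'+k^{-1/2}g(r)(\cos kr,\sin kr)
\]
satisfies \eqref{moments}. The left side of \eqref{flux} remains nonzero.

On $[\frac15,\frac45]$ we have $|\partial_r\sU_k|\ge\sqrt k\,g-C$, while $\sU_k$ is bounded. Elsewhere $\Sigma[\sU_k]\ge k^{-1}(g'^2+k^2g^2-g^2/r^2)$, and $g'\ge g/r$ for $r\le\frac15$. So $\Sigma[\sU_k]\ge g^2$ for large $k$. The two sides of \eqref{flux} are cubic and quadratic, so a suitable nonzero multiple of $\sU_k$ satisfies \eqref{flux}.
\end{proof}

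Fix $\alpha\in[\frac13,\frac25]$; all constants below are uniform in $\alpha$. With $\rho(\xi)=(\xi-1)_+^2(2-\xi)_+^2$ and $s\in[-1,-\frac12]$, let
\begin{equation}\label{background}
\sU=a\,\sU_*(r/d),\qquad a=\frac{\alpha\zeta}{|s|},\qquad d=|s|^{1-3\alpha/2}\rho\big(\zeta/|s|^\alpha\big),
\end{equation}
and $\sU=0$ where $d=0$. Since $a^2d^2=\alpha^2|s|^{-\alpha}\xi^2\rho(\xi)^2$ with $\xi=\zeta/|s|^\alpha$, we have $\partial_s(a^2d^2)=\partial_\zeta(a^3d^2)$. By Lemma \ref{lem:profile}, all three lines of \eqref{laws} vanish. Integrating from $r=0$, we therefore obtain a pair $J$, supported in $r\le d$, with
\begin{equation}\label{nowork}
F[\sU]=D^*J,\qquad\int J\cdot S\,r\,dr=0,\qquad\text{where }S=D\sU.
\end{equation}

The derivatives of $d$ in $(\zeta,s)$ satisfy $|\partial d|^2\le Cd$ and $|\partial^2d|\le C$. It follows that $|v|\le C\sqrt d$, $|\partial_rv|\le C/\sqrt d$ and $|\partial_{\zeta,s}v|\le C$. So the coefficient of $K^{-2}$ in \eqref{residual} is bounded. Also $u[\sU]$ and $J$ are bounded, and the first derivatives of $u[\sU]$ and $P$ are $O(1/d)$ on a cross-section of area $\pi d^2$. In particular these fields belong to $H^1$ in space-time, \eqref{residual} holds in distributions, and
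\begin{equation}\label{bgbounds}
|\nabla u[\sU]|_2\le C,\qquad\|u[\sU](t)\|^2=K\big(E_\alpha+O(K^{-2})\big),
\end{equation}
with a constant $E_\alpha>0$.

\subsection{One dyadic stage}
The residual of $u[\sU]$ has size $K^{-1}$. The next proposition gains a small factor, at no cost in dissipation.

\begin{proposition}\label{prop:stage}
There are $q,C,h_0>0$ with the following property. If $h<h_0$ and $h^{-q}\le K\le e^{1/h}$, there is a Lipschitz divergence-free field $\tilde w$, supported in the tube and vanishing near $t=-K$ and $t=-K/2$, such that
\[
|\tilde w|\le h,\qquad|\nabla\tilde w|\le C,\qquad\nn{\cN(u[\sU]+\tilde w)}\le Ch/K.
\]
\end{proposition}

\begin{proof}
Call a function of $(r,\zeta,s)$ \emph{tame} if, for each $j\ge0$, its derivatives of order $j$ are $O(h^{-C_j})$. Only finitely many derivatives are used. Let $\cO_\delta$ be the set where $r/d$, $\zeta/|s|^\alpha$ and $s$ are at distance at least $\delta$ from the complements of $(0,1)$, $(1,2)$ and $(-1,-\frac12)$ respectively. On $\cO_{h^2}$, the functions $\sU$, $J$, $1/r$ and $1/\Sigma[\sU]$ are tame. So is $1/|S|$, because $\Sigma[\sU]=S\cdot(S+(2V/r,0))$.

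We choose $\omega$, $L$, $1/\ell$ and $h^{-q}$ in this order, each a large power of $1/h$. An exponent $C$ in $h^{-C}$ depends only on the choices already made.

\medskip
\textbf{Step 1. Cutting off the stress.}
Take tame cutoffs $\chi_1(r/d)$ and $\chi_2(\zeta,s)$ whose product is supported in $\cO_{3h^2}$ and equals one on $\cO_{4h^2}$. Take a fixed bump function $\chi_0\ge0$ supported in $(\frac13,\frac23)$. Put
\[
J_1=\chi_2\big(\chi_1J-c\,\chi_0(r/d)S\big),\qquad c=\frac{\int\chi_1J\cdot S\,r\,dr}{\int\chi_0|S|^2r\,dr}.
\]
The denominator is bounded below. By \eqref{nowork} and $|S|\le C/d$, the numerator is $O(h^2d)$. Thus $J_1$ is tame and supported in $\cO_{3h^2}$, and
\begin{equation}\label{cut}
\int J_1\cdot S\,r\,dr=0,\qquad|J-J_1|_2\le Ch.
\end{equation}

\medskip
\textbf{Step 2. Making the stress orthogonal to the shear.}
By \eqref{cut}, the function $\Phi=\int_0^rJ_1\cdot S\,r'dr'$ is supported in $\cO_{3h^2}$. Let $p_2$ be a tame cutoff, equal to one there and supported in $\cO_{2h^2}$. Let $p_1=p_2\int_0^r2\Phi\,dr'/r'$. Then $r(p_2\partial_rp_1-p_1\partial_rp_2)=2\Phi$. With an angle $\vartheta$ as an extra variable, set
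\[
\Psi_1=(p_1\cos\vartheta+p_2\sin\vartheta)\,S^\perp/|S|.
\]
The operator $DD^*$ is diagonal, with entries $-\partial_r^2-r^{-1}\partial_r+4r^{-2}$ and $-\partial_r^2-r^{-1}\partial_r+r^{-2}$. Hence, for any pairs $X$ and $Y$,
\[
Y\cdot DD^*X-X\cdot DD^*Y=-r^{-1}\partial_r\big(r(Y\cdot\partial_rX-X\cdot\partial_rY)\big).
\]
Take $X=p_1S^\perp/|S|$ and $Y=p_2S^\perp/|S|$. We see that the mean in $\vartheta$ of $\partial_\vartheta\Psi_1\cdot DD^*\Psi_1$ is $-r^{-1}\partial_r\Phi=-J_1\cdot S$. So there is a periodic $\Psi_2$, of mean zero in $\vartheta$, with
\[
\partial_\vartheta\Psi_2=-\big(J_1\cdot S+\partial_\vartheta\Psi_1\cdot DD^*\Psi_1\big)S/|S|^2.
\]
Both $\Psi_1$ and $\Psi_2$ are tame and supported in $\cO_{2h^2}$. Now put $\vartheta=\omega s$ and
\[
\Psi=\omega^{-1/2}\Psi_1+\omega^{-1}\Psi_2,\qquad\sU_1=\sU+D^*\Psi,\qquad S_1=D\sU_1,\qquad u_1=u[\sU_1].
\]
Each derivative of $\Psi$ in $(r,\zeta)$ is $O(h^{-C}\omega^{-1/2})$. Therefore
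\[
F[\sU_1]=D^*(J+\partial_s\Psi)+O(h^{-C}\omega^{-1/2})
\]
uniformly. In the product $(J_1+\partial_s\Psi)\cdot S_1$, the term of order $\omega^{1/2}$ vanishes because $\partial_\vartheta\Psi_1\perp S$. The term of order one vanishes by the choice of $\Psi_2$. Hence
\[
J_1+\partial_s\Psi=\mu S_1^\perp+O(h^{-C}\omega^{-1/2}),\qquad\mu=(J_1+\partial_s\Psi)\cdot S_1^\perp/|S_1|^2.
\]
Fix $\omega$ so that these errors, and the $C^1$ norm in space of $u_1-u[\sU]$, are at most $h^2$, and so that $\Sigma[\sU_1]\ge\frac12\Sigma[\sU]$ on $\cO_{h^2}$. Then $\sU_1$ and $1/\Sigma[\sU_1]$ are tame on $\cO_{h^2}$, and $\mu$ is tame and supported in $\cO_{2h^2}$. From \eqref{residual}, \eqref{norms}, \eqref{cut} and $\log K\le1/h$, we get for $q$ large
\begin{equation}\label{afterstep2}
\nn{\cN(u_1)-K^{-1}D^*(\mu S_1^\perp)}\le Ch/K.
\end{equation}

\medskip
\textbf{Step 3. A wave which does no net work.}
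Write $\sU_1=(V_1,W_1)$, $\Omega=V_1/r$ and $Z=S_1+(2\Omega,0)$. Define the matrix $\Lambda$ by $\Lambda b=-2\Omega b_\theta e_r+b_rZ$. In this step we freeze all coefficients at a point of $\cO_{h^2}$. Put
\[
n=Z/|Z|,\qquad\sigma=n\cdot S_1=\Sigma[\sU_1]/|Z|,\qquad\gamma=2\Omega\,(n^\perp)_\theta.
\]
Then $h^C\le\sigma\le h^{-C}$ and $|\gamma|\le h^{-C}$. Moreover $S_1=\sigma n-\gamma n^\perp$, so $S_1^\perp=\sigma n^\perp+\gamma n$. For $\beta=\pm1/L$ and $|\tau|\le L$, define
\[
k(\tau)=-\sigma\tau e_r+n,\qquad b(\tau)=\frac{1+\gamma\beta\tau}{1+\sigma^2\tau^2}(e_r+\sigma\tau n)+\beta n^\perp.
\]
Clearly $k\cdot b=0$. The vector $\dot b+\Lambda b$ has no component along $n^\perp$. Using $|Z|-2\Omega n_\theta=\sigma$, its product with $e_r+\sigma\tau n$ equals $\frac d{d\tau}\big((1+\sigma^2\tau^2)b_r\big)-\gamma\beta=0$. Thus
\begin{equation}\label{ode}
\dot b+\Lambda b\ \text{ is parallel to }k.
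\end{equation}
The explicit formulas also give
\begin{equation}\label{bbounds}
|k||b|\le h^{-C}\quad\text{for }|\tau|\le L,\qquad|b|/|k|\le h^{-C}L^{-2}\quad\text{for }L/2\le|\tau|\le L.
\end{equation}
The even part in $\tau$ of $b_r\,(b_\theta,b_z)$ is
\[
\frac{\beta}{1+\sigma^2\tau^2}\,n^\perp+\frac{2\gamma\beta\sigma\tau^2}{(1+\sigma^2\tau^2)^2}\,n,
\]
and its integral over $\R$ is $\pi\beta\sigma^{-2}S_1^\perp$. Fix an even cutoff $\chi\in C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$. Then
\begin{equation}\label{impulse}
\int\chi(\tau/L)^2\,b_r\,(b_\theta,b_z)\,d\tau=\pi\beta\sigma^{-2}S_1^\perp+O(h^{-C}L^{-2}).
\end{equation}

\medskip
\textbf{Step 4. The pulses.}
Let $N=K^{1/2}L^{-3/2}$; we take $q$ so large that $1/N\le\ell$ and $L/K\le\ell$. Partition the variables $(r,\zeta,t)$ into boxes $Q$ with sides $\ell,\ell,2L$. Keep those boxes for which the value $\mu_Q$ of $\mu$ at the centre is nonzero. For small $\ell$ they lie in $\cO_{h^2}$.

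In such a box, with centre $(r_Q,\zeta_Q,t_Q)$, put $\tau=t-t_Q$. Take $n,\sigma,k,b$ from Step 3 at the centre, with $\beta=\operatorname{sgn}(\mu_Q)/L$. Let $\eta(r,\zeta)$ be a cutoff supported inside the square and equal to one outside a fraction $O(\ell)$ of it, with derivatives of order $j$ bounded by $C_j\ell^{-2j}$. Let $m_Q$ be an integer nearest to $Nr_Qn_\theta$. Define
\begin{gather*}
\phi=m_Q\theta+Nn_zz-\tau\,(m_Q\Omega+Nn_zW_1),\qquad\xi=N^{-1}\nabla\phi,\\
\ba=A_Q\,\eta\,\chi(\tau/L)\,b(\tau),\qquad A_Q^2=\frac{4L^2\sigma^2|\mu_Q|}{\pi K}.
\end{gather*}
In the phase $\phi$, the functions $\Omega$ and $W_1$ are not frozen. Vectors are specified by their cylindrical components, and $\partial_t$ acts on these components.

Let $\fp$ denote any power of $1/h$ which may depend on the choice of $L$ and $\ell$, but not on $q$ or $K$. A \emph{coefficient of order $K^{-j}$} is a field whose components are functions of $(r,\zeta,t)$ on each box, with derivatives in these variables bounded by $\fp K^{-j}$. A field is \emph{negligible} if its norm $\nn\cdot$ is at most $\fp K^{-5/4}$. For $q$ large, negligible terms contribute at most $h/K$.

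From the definition of $\phi$, the function $(\partial_t+u_1\cdot\nabla)\phi$ is a coefficient of order $K^{-1/2}$, and
\[
|\xi-k|+|\partial_t(\xi-k)|\le h^{-C}L\ell.
\]
In particular $|\xi|\ge|k|/2\ge\frac12$ for small $\ell$. Let $\ba'$ be the projection of $\ba$ onto $\xi^\perp$. Since $k\cdot b=0$,
\begin{equation}\label{proj}
|\ba'-\ba|+|\partial_t(\ba'-\ba)|\le(L/h)^C\ell K^{-1/2}.
\end{equation}
On each box define the divergence-free field
\[
w=-\nabla\times\Big(\frac{\xi\times\ba}{N|\xi|^2}\sin\phi\Big)=\ba'\cos\phi+\mathbf c\sin\phi.
\]
Here $\ba'$ is of order $K^{-1/2}$ and $\mathbf c$ is of order $K^{-1}$. Pulses from different boxes have disjoint supports. By \eqref{bbounds},
\begin{equation}\label{gradw}
|w|\le\fp K^{-1/2},\qquad|\nabla w|\le h^{-C}NA_Q+\fp K^{-1/2}\le h^{-C}L^{-1/2}+\fp K^{-1/2}.
\end{equation}

We need one estimate for oscillating terms. Let $\bg$ be a coefficient of order $K^{-1/2}$, supported inside the boxes, and let $j\in\{1,2\}$. Then
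\[
\bg e^{ij\phi}=\nabla\cdot\Big(\frac{\bg\otimes\xi}{ijN|\xi|^2}e^{ij\phi}\Big)-\frac1{ijN}\nabla\cdot\Big(\frac{\bg\otimes\xi}{|\xi|^2}\Big)e^{ij\phi}.
\]
Applying this identity once more to the last term and using \eqref{norms}, we obtain
\begin{equation}\label{osc}
\nn{\bg e^{ij\phi}}\le CN^{-1}\sup\big(|\bg|/|\xi|\big)+\fp K^{-5/4}.
\end{equation}
In particular, $\bg e^{ij\phi}$ is negligible if $\bg$ is of order $K^{-1}$.

\medskip
\textbf{Step 5. The linear terms.}
The radial component of $u_1$ and the $z$-derivatives of all coefficients carry a factor $K^{-1}$. So, in cylindrical components,
\[
\partial_tw+u_1\cdot\nabla w+w\cdot\nabla u_1=(\partial_t\ba'+\Lambda\ba')\cos\phi,
\]
up to oscillating terms with coefficients of order $K^{-1}$, which are negligible. The matrix $\Lambda$ differs from its frozen value by $O(h^{-C}\ell)$. By \eqref{ode} and \eqref{proj},
\[
\partial_t\ba'+\Lambda\ba'=\varpi\,\xi+\bg,\qquad|\bg|\le CA_QL^{-1}|b|\,\mathbf 1_{|\tau|\ge L/2}+(L/h)^C\ell K^{-1/2},
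\]
where $\varpi$ is a scalar coefficient of order $K^{-1/2}$. The field $\varpi\xi\cos\phi$ equals $\nabla(N^{-1}\varpi\sin\phi)$ up to a negligible term. Finally, $A_Q/N\le h^{-C}L^{5/2}/K$. So \eqref{bbounds} and \eqref{osc} give
\begin{equation}\label{linear}
\nn{\partial_tw+u_1\cdot\nabla w+w\cdot\nabla u_1}\le\big(h^{-C}L^{-1/2}+(L/h)^C\ell\big)K^{-1}+\fp K^{-5/4}.
\end{equation}

\medskip
\textbf{Step 6. The quadratic terms.}
We have $w\otimes w=\frac12\ba'\otimes\ba'\,(1+\cos2\phi)+O(\fp K^{-3/2})$. Since $\ba'\cdot\nabla\phi=0$, the divergence of the oscillating part has a coefficient of order $K^{-1}$, so it is negligible. By \eqref{proj} and \eqref{norms}, replacing $\ba'$ with $\ba$ in the remaining part costs at most $(L/h)^C\ell/K$.

Put $j=\frac12\ba_r(\ba_\theta,\ba_z)$. The divergence of the axisymmetric tensor $\frac12\ba\otimes\ba$ is
\[
-D^*j+\varrho\,e_r+O(\fp K^{-2}),
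\]
with $\varrho$ of order $K^{-1}$. Any such radial field is negligible, because $\varrho\,e_r=\nabla\big(-\int_r^\infty\varrho\,dr'\big)+O(\fp K^{-2})$.

Let $\bar j$ be the average of $j$ over the time interval of the box. To remove $j-\bar j$, put on each box
\[
\Theta=\int_{t_Q-L}^t(j-\bar j)\,dt',\qquad w^c=K^{-1}\partial_\zeta\Theta_z\,e_r+D^*\Theta.
\]
The field $w^c$ is divergence-free and vanishes at both ends of each time interval. It is Lipschitz, and both $w^c$ and $\nabla w^c$ are $O(\fp K^{-1})$. Moreover
\[
\partial_tw^c+u_1\cdot\nabla w^c+w^c\cdot\nabla u_1=D^*(j-\bar j)-2\Omega w^c_\theta\,e_r+O(\fp K^{-2}),
\]
and the radial term is again negligible. The products $w^c\otimes w$, $w\otimes w^c$ and $w^c\otimes w^c$ are $O(\fp K^{-3/2})$, so their divergences are negligible. Thus the terms of $\cN(u_1+w+w^c)-\cN(u_1)$ not covered by \eqref{linear} add up to $-D^*\bar j$, with an error at most $(L/h)^C\ell/K+\fp K^{-5/4}$.

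By \eqref{impulse} and the choice of $A_Q$, on each box
\[
\bar j=K^{-1}\eta^2\big(\mu_QS_1^\perp+O(h^{-C}/L)\big),
\]
with $S_1$ evaluated at the centre. The function $\mu S_1^\perp$ is tame, and $\eta\ne1$ only on a fraction $O(\ell)$ of each box. Hence
\begin{equation}\label{match}
|K^{-1}\mu S_1^\perp-\bar j|_2\le h^{-C}\big(L^{-1}+\ell^{1/2}\big)K^{-1}.
\end{equation}

\medskip
\textbf{Step 7. Conclusion.}
Let $\tilde w=u_1-u[\sU]+w+w^c$. By \eqref{afterstep2}, \eqref{linear} and \eqref{match},
\[
K\,\nn{\cN(u[\sU]+\tilde w)}\le Ch+h^{-C}L^{-1/2}+(L/h)^C\ell^{1/2}+\fp K^{-1/4}.
\]
The exponent in the second term does not depend on $L$ or $\ell$, and the one in the third does not depend on $\ell$. Choose $L$, then $\ell$, then $q$, so that each of the last three terms is at most $h$. The bounds on $\tilde w$ follow from Step 2, \eqref{gradw} and the bounds on $w^c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:anomaly}}
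Fix $\alpha\in(\frac13,\frac25)$ so close to $\frac13$ that $1-\frac52\alpha>q(3\alpha-1)$. Let $\kappa^2=E/E_\alpha$ and $\tau_n=2^{-n}$, and define
\[
a_n=\tau_n^{\alpha-1},\qquad\delta_n=\kappa\tau_n^{1-3\alpha/2},\qquad K_n=\kappa^{-1}\tau_n^{5\alpha/2-1},\qquad h_n=\frac{K_n}{a_n\delta_n}=\kappa^{-2}\tau_n^{3\alpha-1}.
\]
Then $a_n^2\delta_n^3K_n=\kappa^2$ and $\sum_nh_n<\infty$. For large $n$ we have $h_n<h_0$ and $h_n^{-q}\le K_n\le e^{1/h_n}$. Let $u_n=u[\sU]+\tilde w$ be given by Proposition \ref{prop:stage} for $(h_n,K_n)$, and put
\[
u(x,t)=a_nu_n(x/\delta_n,\ a_nt/\delta_n),\qquad-\tau_n\le t\le-\tau_{n+1}.
\]
Near the ends of each interval the perturbation vanishes. There the tangential part of $u$ is
\[
\frac{\alpha z}{|t|}\,\sU_*\Big(\frac r{\kappa|t|^{1-3\alpha/2}\rho(z/|t|^\alpha)}\Big),
\]
which does not depend on $n$, and the radial part is determined by incompressibility. So the pieces fit together.

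By scaling, \eqref{bgbounds} and Proposition \ref{prop:stage},
\[
\int_{-\tau_n}^{-\tau_{n+1}}\big(\|\nabla u\|^2+\|\cN(u)\|_*^2\big)dt\le Ca_n\delta_n^2K_n^2+Ca_n^3\delta_n^4h_n^2=2C\kappa^2h_n,
\]
which is summable. On the same interval $\|u(t)\|^2=\kappa^2(E_\alpha+O(h_n))$, and this tends to $E$. The support lies in $\{r\le\delta_n,\ 0\le z\le2\tau_n^\alpha\}$, so $u(t)\rightharpoonup0$ as $t\uparrow0$. We set $u(0)=0$.

Keep only those $n$ for which the support lies in the ball of radius $\frac14$ and $\tau_n<T$, and regard $u$ as a field on $\TT^3$. A periodic divergence-free test field of mean zero can be written $\varphi=\nabla\times\psi$ with $\|\psi\|_{H^2}\le C\|\nabla\varphi\|$. Cutting off $\psi$, and noting that $\cN(u)$ has mean zero, gives $\|\partial_tu+B(u)\|_{-1}\le C\|\cN(u)\|_*$. Now translate time so that the collapse occurs at $T$. On the remaining initial interval, interpolate linearly in time between $0$ and the first value of $u$, which lies in $H^1\cap L^\infty$. The resulting path belongs to $\XX$, has $\cJ(u)<\infty$, and satisfies i) and ii).

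On $[0,t]$ with $t<T$, the path is bounded, so $B(u)$ and $\partial_tu$ belong to $L^2_tH^{-1}_x$. We may therefore test the equation with $u$, and $\cE_t(u)=0$. Letting $t\uparrow T$ and using $u(T)=0$ gives $\cE_T(u)=-E/2$. This is iii).

Finally, let $v\in\XX$ have the same datum and force as $u$ and satisfy the energy inequality. For $t<T$, the regularity just noted justifies the usual relative energy inequality
\[
\frac12\|(v-u)(t)\|^2+\int_0^t\|\nabla(v-u)\|^2ds\le\int_0^t\|u\|_{L^\infty}\|v-u\|\,\|\nabla(v-u)\|\,ds.
\]
Gr\"onwall's lemma gives $v=u$ on $[0,T)$, and weak continuity gives $v(T)=u(T)$. This proves iv).\qed

\section{From Anomalous Dissipation to Large Deviations}\label{sec:failure}

\begin{proof}[Proof of Theorem \ref{thm:failure}]
Let $u$ be given by Theorem \ref{thm:anomaly} and put $v=\fT u$. Then $v(0)=0$, $\cJ(v)<\infty$, and $\|v(t)\|^2\to E$ as $t\downarrow0$. By the second identity in \eqref{reversal}, $\cE_t(v)=E/2$ for every $t>0$. Hence $\cI^+(v)=\cI(v)+E$. Since $v\in\fT\cC$, the local upper and lower rates at $v$ both equal $\cI^+(v)$, by Sections \ref{sec:UB}--\ref{sec:LB} and Lemma \ref{lem:tilt}. This proves ii).

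For i), let $u_0^\star$ be the zero of $\cI_0$. Let $\bar u$ be a Leray-Hopf solution of the unforced equations starting from $u_0^\star$. By Leray's theorem on epochs of regularity \cite{RRS}, we may take $\bar u$ to be bounded on $[t_1,t_2]\times\TT^3$ for some $0<t_1<t_2<T$. For $\tau<t_2-t_1$, define $u^\tau$ to be $\bar u$ on $[0,t_1]$ and $\bar u+v(\cdot-t_1)$ on $[t_1,t_1+\tau]$. Continue it after $t_1+\tau$ as an unforced Leray-Hopf solution. Then $u^\tau\in\XX$.

The force of $u^\tau$ vanishes outside $[t_1,t_1+\tau]$. On that interval it equals $f_v+\mathbf P\nabla\cdot(\bar u\otimes v+v\otimes\bar u)$, with $v$ shifted in time. Thus
\[
\cI(u^\tau)\le2\cJ_{[0,\tau]}(v)+C\tau\sup_{[t_1,t_2]}\|\bar u\|_{L^\infty}^2\sup_t\|v(t)\|^2\longrightarrow0\qquad\text{as }\tau\to0.
\]
On the other hand, $\liminf_{\tau\to0}\|u^\tau(t_1+\tau)\|\ge\sqrt E-\|u_0^\star\|$. Since $E$ is arbitrary, $\inf_{\cU_R}\cI=0$ for every $R$. The sets $\cU_R$ are open because the norm is weakly lower semicontinuous.

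It remains to bound $\mu^\eps(\cU_R)$. In each model of \cite{GHW}, the energy inequality and the scaling relation give
\[
\|U(t)\|^2\le\|U(0)\|^2+2M_t-2\int_0^t\|\nabla U\|^2ds+o(1),
\]
where $o(1)$ is deterministic and $M$ is a continuous local martingale with $\langle M\rangle_t\le\eps\int_0^t\|\nabla U\|^2ds$. The maximal inequality for the supermartingale $\exp(2\eps^{-1}M-2\eps^{-2}\langle M\rangle)$ yields
\[
\mu^\eps(\cU_R)\le\PP\big(\|U(0)\|^2>R/2\big)+e^{-(R/2-o(1))/\eps}.
\]
By \cite[Assumption 2.1]{GHW}, $\limsup\eps\log\E\exp(\eta\|U(0)\|^2/\eps)<\infty$ for some $\eta>0$. Chebyshev's inequality now completes the proof.
\end{proof}

\end{document}
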